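\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dvg}{div}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}

\begin{document}

\title[Transportation Distance and the Structure of Groups]{Transportation Distance between Random Walks Characterizes Virtually Nilpotent and Virtually Abelian Groups}
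\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fm_x^n$ be the distribution after $n$ steps of the lazy simple random walk from a vertex $x$ in any Cayley graph of an infinite finitely generated group. We prove that the group is virtually nilpotent if and only if $W_2(\fm_x^n,\fm_y^n)$ stays bounded in $n$ for adjacent $x,y$. We also prove that the group is virtually abelian if and only if $W_1(\fm_x^n,\fm_y^n)\le\dist(x,y)+O(1)$, and if and only if, for some $p>1$, the coarse Ricci curvature defined by $W_p$ is asymptotically nonnegative at large scales. On any graph of bounded degree, boundedness of $W_p$ for one $p>2$ implies polynomial growth. Linear groups and solvable groups which are not virtually nilpotent have large-scale Ollivier--Ricci curvature at most $-1$.
\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on Ricci curvature can be expressed through optimal transport. By a theorem of von Renesse and Sturm \cite{vRS}, a complete Riemannian manifold has nonnegative Ricci curvature exactly when the heat flow does not increase the transportation distance $W_p$, and the choice of $p\ge1$ is immaterial. Ollivier \cite{Oll} used the case $p=1$ to define curvature for Markov chains. On a graph, let $\fm_x^n$ be the distribution after $n$ steps of the simple random walk from $x$ with laziness $1/2$. The quantity
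\[
\kappa_{n,p}(x,y):=1-\frac{W_p(\fm_x^n,\fm_y^n)}{\dist(x,y)}
\]
is the Ollivier--Ricci curvature when $n=p=1$, and its $n$-scale version when $p=1$.

One-step curvature of a Cayley graph depends on the generators, so it is natural to look for the group in the behavior as $n\to\infty$. Ollivier \cite[Problem C]{OllS} asked whether the curvature of a nilpotent group tends to zero at large scales. With this motivation, Jiradilok and Kamtue \cite{JK} computed the linear asymptotics of $W_1(\fm_x^n,\fm_y^n)$ on regular trees and asked what happens on other Cayley graphs. Brena and Bru\`e \cite{BB} recently answered Ollivier's question: among virtually nilpotent groups, the curvature tends to zero only for the virtually abelian ones.

In the opposite direction, one would like to deduce the structure of the group from its curvature. Following work of Salez \cite{Sal}, Brena, Hutchcroft and M\"unch \cite{BHM} proved that transitive graphs with $\kappa_{1,1}\ge0$ have polynomial growth. This is now known for all graphs of bounded degree \cite{BCH,DLZ}, and also under nonnegative Bakry--\'Emery curvature \cite{GHH}. These theorems assume an exact sign condition at the scale of one step. As far as we know, no earlier result obtains polynomial growth from a negative lower bound on Ollivier-type curvature, or from a hypothesis on large scales alone.

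\medskip

To state our results, define the \emph{large-scale curvature} of an infinite graph by
\[
\kappa_p:=\lim_{R\to\infty}\ \inf\{\kappa_{n,p}(x,y): n\ge R,\ \dist(x,y)\ge R\}\in[-\infty,0].
\]
It is finite exactly when
\[
K_p:=\sup_{n\ge0}\ \sup_{x\sim y}W_p(\fm_x^n,\fm_y^n)
\]
is finite. Let $\Gamma$ be an arbitrary infinite finitely generated group, with any finite symmetric generating set. The first main result, Theorem \ref{thm:nilp}, adds a transportation criterion to Gromov's theorem on polynomial growth:
\[
\Gamma\text{ is virtually nilpotent}\iff K_2<\infty\iff K_p<\infty\text{ for all }p<\infty.
\]
The second main result, Theorem \ref{thm:ab}, says that for every $p\in(1,\infty)$,
\begin{align*}
\Gamma\text{ is virtually abelian}&\iff\kappa_p=0\\
&\iff\sup_{n,x,y}\big(W_1(\fm_x^n,\fm_y^n)-\dist(x,y)\big)<\infty.
\end{align*}
The case where the last supremum is zero is the theorem of \cite{BHM,BB} on nonnegatively curved Cayley graphs. Together, the two results sort all infinite finitely generated groups into three classes, independently of the generators:
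\begin{center}
\begin{tabular}{|c|l|}
\hline
$\kappa_2=0$ & virtually abelian\\
$-\infty<\kappa_2<0$ & virtually nilpotent, not virtually abelian\\
$\kappa_2=-\infty$ & all other groups\\
\hline
\end{tabular}
\end{center}

The third result, Theorem \ref{thm:graph}, needs no symmetry. A graph of bounded degree with $K_p<\infty$ has polynomial growth if $p>2$, and subexponential growth if $p>1$. The fourth, Theorem \ref{thm:solv}, is a universal gap for Ollivier's original cost: a linear or virtually solvable group with $\kappa_1>-1$ is virtually nilpotent. We do not decide whether $\kappa_1=0$ alone forces an arbitrary group to be virtually abelian.

\medskip

Our starting point is that a coupling at bounded distance turns a derivative of $P^nf$ into a martingale increment, at a time of our choice. Averaging over that time gives bounds of order $n^{-1/2}$, whatever the value of $K_p$. Several familiar ideas enter afterwards.
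\begin{itemize}
\item The link between gradients and entropy increments is found in \cite{EK,BDKY,Gou}.
\item For $p=2$ we prove an approximate discrete form of Kuwada's duality \cite{Kuw}, and adapt the log-Harnack argument of R\"ockner and Wang \cite{RW}.
\item For vanishing curvature we use exponentials of extremal Lipschitz extensions, in the spirit of M\"unch \cite{Mun}.
\item The bound $K_p<\infty$ for nilpotent groups is a discrete counterpart of results on Lie groups \cite{DM,Mel,Kuw,BJ}. We obtain it from flows, in the manner of Benamou and Brenier \cite{BeBr}.
\end{itemize}

Section \ref{sec:rev} collects preliminaries, and Section \ref{sec:growth} treats general graphs. Section \ref{sec:har} reduces virtual nilpotency to a Harnack property, which is verified in Sections \ref{sec:quad} and \ref{sec:flat}. Section \ref{sec:flow} constructs couplings on groups of polynomial growth. The two characterizations follow in Section \ref{sec:main}. Section \ref{sec:solv} concerns linear and solvable groups, and Section \ref{sec:open} records what remains open.

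\section{Review of Transportation Distances and Random Walks}\label{sec:rev}

Throughout, $\cG=(V,E)$ is an infinite connected simple graph with degrees at most $D$, and $B(x,r)$ is a closed ball. For probability measures $\nu,\nu'$ and $1\le p<\infty$, the distance $W_p(\nu,\nu')$ is the minimum of $(\bbE\dist(X,Y)^p)^{1/p}$ over couplings $(X,Y)$ of $\nu$ and $\nu'$. It is a metric, and it is nondecreasing in $p$. The letters $c,C$ denote positive constants which may change from line to line.

The walk $(X_j)$ has transition operator $P$, where $P(x,x)=1/2$ and $P(x,y)=1/(2\deg x)$ for $y\sim x$. Thus $\fm_x^n=P^n(x,\cdot)$. Write $|\nabla f|(x):=\max_{y\sim x}|f(y)-f(x)|$ and $\Lip f:=\sup|\nabla f|$. Then $1\le K_1\le K_p$ and $\Lip(P^nf)\le K_1\Lip f$. We also use the nonincreasing sequence
\[
v_n:=\sup_{x\sim y}\|\fm_x^n-\fm_y^n\|_{\rm TV}=\sup_{0\le f\le1}\Lip(P^nf).
\]

Put $\eta:=1/(2D)$. Since $P^L(w,z)\ge\eta^L$ for $z\in B(w,L)$, every function $g$ satisfies
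\begin{equation}\label{eq:osc}
|g(z)-g(z')|\le\eta^{-L}\,\bbE_w|g(X_L)-P^Lg(w)|\qquad\text{for }z,z'\in B(w,L).
\end{equation}
Chebyshev's inequality for the number of non-lazy steps gives
\begin{equation}\label{eq:lazy}
\bbP\big(\dist(X_{j-L},X_j)>3L/4\big)\le4/L.
\end{equation}

\begin{lemma}\label{lem:kappa}
We have $\kappa_p\le0$, and $\kappa_p>-\infty$ if and only if $K_p<\infty$.
\end{lemma}
\begin{proof}
The first claim follows from $|W_p(\fm_x^n,\fm_y^n)-\dist(x,y)|\le2n$. The triangle inequality gives $\kappa_p\ge1-K_p$. Conversely, suppose that $W_p(\fm_x^n,\fm_z^n)\le C\dist(x,z)$ whenever $n,\dist(x,z)\ge R$. Given $x\sim y$, pass through a vertex $z$ at distance $R+1$ from $x$. This bounds $W_p(\fm_x^n,\fm_y^n)$ by $C(2R+3)$ for $n\ge R$. For smaller $n$ it is at most $2R+1$.
\end{proof}

\begin{lemma}\label{lem:mart}
Suppose $K_1<\infty$ and $\Lip\psi\le1$. For the walk from $x$, consider the martingale $Z_j:=P^{\tau-j}\psi(X_j)$, $0\le j\le\tau$, and put $\dev(x):=\bbE|Z_\tau-Z_0|$.
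\begin{enumerate}
\item[(i)] $\Var Z_j\le4K_1^2\tau$.
\item[(ii)] If $\Var Z_\tau\ge c\tau$, then $\dev(x)\ge c'\sqrt\tau$, where $c'>0$ depends only on $c,K_1$.
\item[(iii)] $P^\tau e^{\lambda\psi}(x)\ge e^{\lambda P^\tau\psi(x)}\big(1+\lambda^2\dev(x)^2/8\big)$ for all $\lambda>0$.
\item[(iv)] $\Lip(\dev)\le2K_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The increments are bounded by $2K_1$. This gives (i) and, by Azuma's inequality, $\bbE Z^4\le C\tau^2$ for $Z:=Z_\tau-Z_0$. Now (ii) follows from $\bbE Z^2\le(\bbE|Z|)^{2/3}(\bbE Z^4)^{1/3}$. For (iii), use $e^t\ge1+t+t_+^2/2$ and $\bbE Z_+=\bbE|Z|/2$. For (iv), note that $\dev(x)=P^\tau|\psi-t|(x)$ with $t=P^\tau\psi(x)$.
\end{proof}

\section{Bounded Transportation Distance and Volume Growth}\label{sec:growth}

This section leads to Theorem \ref{thm:graph}. We first express a gradient through a martingale increment, up to an event of small probability.

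\begin{lemma}\label{lem:key}
Suppose $K_p<\infty$ for some $p\ge1$. Let $x\sim y$, let $T\ge2L\ge2$, and let $f$ be any function. There exist $j\in[L,T/2]$, a coupling $(X,Y)$ of $\fm_x^j$ and $\fm_y^j$ with $\|\dist(X,Y)\|_p\le K_p$, and an event $\cB$ with $\bbP(\cB)\le8K_p/L$, such that
\[
|P^Tf(y)-P^Tf(x)|\le C_L\sqrt{\frac{\Var_xf(X_T)}{T}}+\bbE\big[|P^{T-j}f(Y)-P^{T-j}f(X)|\,\mathbf 1_\cB\big].
\]
Here $C_L:=2\sqrt L\,\eta^{-L}$.
\end{lemma}
\begin{proof}
Run the walk from $x$ and put $Z_j:=P^{T-j}f(X_j)$. The interval $[L,T/2]$ contains at least $T/(4L)$ multiples of $L$. By orthogonality of increments, one such multiple $j$ satisfies
\[
\bbE(Z_j-Z_{j-L})^2\le4L\Var_xf(X_T)/T.
\]
Let $X:=X_j$, couple $Y$ to it optimally, and put $\cB:=\{\dist(X_{j-L},Y)>L\}$. By \eqref{eq:lazy} and Markov's inequality, $\bbP(\cB)\le4/L+4K_p/L$.

Let $g:=P^{T-j}f$, so that $P^Tf(y)-P^Tf(x)=\bbE[g(Y)-g(X)]$. Outside $\cB$, both $X$ and $Y$ lie in $B(X_{j-L},L)$, and \eqref{eq:osc} gives
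\[
|g(Y)-g(X)|\le\eta^{-L}\,\bbE\big[|Z_j-Z_{j-L}|\,\big|\,X_{j-L}\big].
\]
Taking expectations finishes the proof.
\end{proof}

\begin{corollary}\label{cor:key}
\textup{(i)} If $K_1<\infty$, then $v_n\to0$.

\textup{(ii)} If $K_p<\infty$ for some $p>1$, then there is $c>0$ such that, for all large $T$, the conditions $\Lip\psi\le1$ and $|\nabla P^T\psi|(x)\ge1/2$ imply $\Var_x\psi(X_T)\ge cT$.
\end{corollary}
\begin{proof}
For (i), Lemma \ref{lem:key} gives $v_T\le C_L/\sqrt T+8K_1/L$ for $T\ge2L$. For (ii), the last term in the lemma is at most $K_1K_p(8K_p/L)^{1-1/p}$. Fix $L$ so that this is at most $1/4$.
\end{proof}

For $1<\beta\le2$, with conjugate exponent $\beta'\ge2$, consider the metric
\[
H_\beta(\nu,\nu'):=\|\nu^{1/\beta}-\nu'^{\,1/\beta}\|_{\ell^\beta(V)}\le2.
\]
For $a\ge b\ge0$ we have
\begin{equation}\label{eq:elem}
a^{1/\beta'}(a^{1/\beta}-b^{1/\beta})\le a-b\le\beta\,a^{1/\beta'}(a^{1/\beta}-b^{1/\beta}).
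\end{equation}
The duality between $\ell^\beta$ and $\ell^{\beta'}$ therefore gives
\begin{equation}\label{eq:dual}
\tfrac12H_\beta(\nu,\nu')\le\sup\big\{|\nu f-\nu'f|:\ \nu|f|^{\beta'}+\nu'|f|^{\beta'}\le1\big\}\le2H_\beta(\nu,\nu').
\end{equation}

\begin{proposition}\label{prop:hell}
Suppose $K_p<\infty$, $1<\beta\le2$ and $\beta<p$. Then
\[
h_n:=\sup_{x\sim y}H_\beta(\fm_x^n,\fm_y^n)\le A/\sqrt n\qquad(n\ge1),
\]
where $A$ depends only on $D,p,\beta,K_p$. In particular, $v_n\le4A/\sqrt n$.
\end{proposition}
\begin{proof}
Choose $L$ with $2\sqrt2\,K_p(8K_p/L)^{1/\beta-1/p}\le1/4$, and let $A:=4C_L$. The claim is trivial for $n<2L$. Assume it for all $n<T$, where $T\ge2L$.

Let $x\sim y$ and $P^T|f|^{\beta'}(x)+P^T|f|^{\beta'}(y)\le1$. Then $\Var_xf(X_T)\le1$. By \eqref{eq:dual}, the triangle inequality for $H_\beta$, and H\"older's inequality, the last term in Lemma \ref{lem:key} is at most
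\begin{multline*}
2h_{T-j}\,\bbE\Big[\dist(X,Y)\mathbf 1_\cB\big(P^{T-j}|f|^{\beta'}(X)+P^{T-j}|f|^{\beta'}(Y)\big)^{1/\beta'}\Big]\\
\le2h_{T-j}K_p\,\bbP(\cB)^{1/\beta-1/p}\le\frac{A}{4\sqrt T}.
\end{multline*}
Hence \eqref{eq:dual} gives $h_T\le2(C_L+A/4)/\sqrt T=A/\sqrt T$. It also gives $v_n\le4h_n$.
\end{proof}

\begin{theorem}\label{thm:graph}
Let $\cG$ have degrees at most $D$, and suppose $K_p<\infty$. The following hold for all $x\in V$ and $r\ge1$.
\begin{enumerate}
\item[(i)] If $p>2$, then $|B(x,r)|\le(r+1)^C$, where $C=C(D,p,K_p)$.
\item[(ii)] If $1<p\le2$ and $2-p<\gamma<1$, then $|B(x,r)|\le\exp(Cr^\gamma)$, where $C=C(D,p,\gamma,K_p)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\beta=2$ in (i) and $\beta=2-\gamma$ in (ii). Let $\Ent$ denote Shannon entropy, and write $w:=\fm_x^{n+1}=\sum_yP(x,y)\fm_y^n$. Using $\log t\le t-1$, and then the fact that the mean minimizes the mean square deviation, we find
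\begin{align*}
\Ent(w)-\sum_yP(x,y)\Ent(\fm_y^n)&=\sum_{y,z}P(x,y)\,\fm_y^n(z)\log\frac{\fm_y^n(z)}{w(z)}\\
&\le\sum_{y,z}P(x,y)\frac{(\fm_y^n(z)-\fm_x^n(z))^2}{w(z)}\le\frac4\eta\,h_n^\beta.
\end{align*}
The last step uses $w\ge\eta\max(\fm_x^n,\fm_y^n)$ for $y\sim x$, together with the consequence $(a-b)^2/a\le4(a^{1/\beta}-b^{1/\beta})^\beta$ of \eqref{eq:elem}. Summing over $n$, we see that $E_n:=\sup_x\Ent(\fm_x^n)$ is at most $C\log(n+1)$ in case (i), and at most $Cn^{\gamma/2}$ in case (ii).

The set $U:=\{z:\fm_x^n(z)\ge e^{-2E_n}\}$ has at most $e^{2E_n}$ elements, and $\fm_x^n(U)\ge1/2$ by Markov's inequality. Take $n:=\lceil(16Ar)^2\rceil$. Then $\fm_y^n(U)\ge1/2-rv_n\ge1/4$ for all $y\in B(x,r)$. Reversibility gives $\sum_y\fm_y^n(z)\le D$ for each $z$. Therefore $|B(x,r)|\le4De^{2E_n}$.
\end{proof}

\section{A Harnack Property for Cayley Graphs}\label{sec:har}

From now on, $\cG$ is the Cayley graph of an infinite group $\Gamma$ with a finite symmetric generating set $S\not\ni e$. Its edges are the pairs $\{z,zs\}$ with $s\in S$, and $|z|:=\dist(e,z)$. The measures $\mu^n:=\fm_e^n$ are the convolution powers of $\mu:=\fm_e^1$. We have $\fm_x^n(z)=\mu^n(x^{-1}z)$ and $\mu^n(z^{-1})=\mu^n(z)$. To reach the exponents $p\le2$, we will prove volume doubling directly.

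\begin{lemma}\label{lem:parts}
For every Lipschitz function $g$, we have $\|P^{n+1}g-P^ng\|_\infty\le v_n\Lip g$. In particular, $\bbE_e|X_n|\le v_0+\dots+v_{n-1}$.
\end{lemma}
\begin{proof}
Summation by parts gives
\[
P^n(P-I)g(x)=-\frac12\sum_{s\in S}\mu(s)\sum_z\big(\fm_x^n(zs)-\fm_x^n(z)\big)\big(g(zs)-g(z)\big).
\]
By translation and inversion, $\sum_z|\fm_x^n(zs)-\fm_x^n(z)|=\|\fm_s^n-\fm_e^n\|_1\le2v_n$. For the second claim, take $g(z)=|z|$.
\end{proof}

\begin{definition}
The Cayley graph has the \emph{Harnack property} if $v_n=O(n^{-1/2})$ and, for every $M\ge1$, there is $c>0$ such that for all large $T$, all $x,y\in\Gamma$ and all $U\subseteq\Gamma$,
\[
\dist(x,y)\le M\sqrt T\ \text{ and }\ \fm_y^{3T}(U)\ge\tfrac12\quad\Longrightarrow\quad\fm_x^{3T}(U)\ge c.
\]
\end{definition}

\begin{proposition}\label{prop:har}
The Harnack property implies that $\Gamma$ is virtually nilpotent.
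\end{proposition}
\begin{proof}
By Lemma \ref{lem:parts}, there is $M$ with $\bbE_e|X_{3T}|\le M\sqrt T/4$ for all $T$. Put $r:=M\sqrt T/2$ and $U:=B(e,r)$. Then $\fm_e^{3T}(U)\ge1/2$, so $\fm_x^{3T}(U)\ge c$ for all $x\in B(e,2r)$ when $T$ is large. Since $P$ is symmetric, summing over $x$ gives $c|B(e,2r)|\le|B(e,r)|$. Taking $T=4^k$ shows that $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gro}, it is virtually nilpotent.
\end{proof}

\section{The Quadratic Cost}\label{sec:quad}

Here we deduce the Harnack property from $K:=K_2<\infty$. Proposition \ref{prop:hell} already gives $v_n\le A/\sqrt n$ for some $A$. On a geodesic space, a bound on $W_2$ is dual to a gradient estimate \cite{Kuw}. An edge cannot be subdivided, so we prove a substitute for almost harmonic functions. It is essential that $C_1$ below does not depend on $\delta$.

\begin{lemma}\label{lem:BE}
There is $C_1$ with the following property. For every $\delta>0$ there is $\zeta>0$ such that, if $\Lip\phi\le1$, $\|P\phi-\phi\|_\infty\le\zeta$ and $j\ge1/\zeta$, then
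\[
|\nabla P^j\phi|^2\le C_1P^{j-1}|\nabla\phi|^2+\delta.
\]
\end{lemma}
\begin{proof}
Put $L_0:=\lceil2K^2\rceil$ and $C_1:=4K^4\eta^{-L_0}$. Write $G_L(w):=\max_{B(w,L)}|\nabla\phi|\le1$. Couple $\fm_x^n$ and $\fm_y^n$ optimally, where $y\sim x$, and split according to whether the distance exceeds $L$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:split}
|\nabla P^n\phi|(x)\le K\big(P^nG_L^2(x)\big)^{1/2}+\frac{K^2}{L}\,G_{3n+1}(x).
\end{equation}
Apply this with $L_0$ in place of $L$ at each $x\in B(w,L)$. Since $\|P^n\phi-\phi\|_\infty\le n\zeta$ and $G_{L_0}^2\le\eta^{-L_0}P^{L_0}G_0^2$, we obtain, for all $L,n$,
\begin{equation}\label{eq:local}
G_L(w)\le2n\zeta+K\big(\eta^{-L_0}P^{n+L_0}G_0^2(w)+Lv_n\big)^{1/2}+\tfrac12G_{L+3n+1}(w).
\end{equation}

Suppose that the lemma fails for some $\delta$. Take counterexamples $\phi_i,j_i$ at vertices $z_i$, with $\zeta_i\to0$. Passing to a subsequence, assume that the corresponding functions $G_L$ have norms in $L^2(\fm_{z_i}^{j_i})$ converging to a limit $\gamma_L$, for every $L$. Put $\gamma_\infty:=\sup_L\gamma_L\le1$. Since $\|\fm_z^{j+1}-\fm_z^j\|_{\rm TV}\le v_j\to0$, these limits do not change when $j_i$ is shifted by a fixed integer. Taking norms in \eqref{eq:local} gives
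\[
\gamma_L\le K\big(\eta^{-L_0}\gamma_0^2+Lv_n\big)^{1/2}+\tfrac12\gamma_\infty.
\]
Let $n\to\infty$ and then $L\to\infty$ to get $\gamma_\infty\le2K\eta^{-L_0/2}\gamma_0$. Now \eqref{eq:split}, with $n=j_i$ and $L$ arbitrarily large, yields
\[
\limsup_i|\nabla P^{j_i}\phi_i|^2(z_i)\le K^2\gamma_\infty^2\le C_1\gamma_0^2=C_1\lim_iP^{j_i-1}|\nabla\phi_i|^2(z_i).
\]
This contradicts the choice of the sequence.
\end{proof}

\begin{proposition}\label{prop:quad}
If $K_2<\infty$, then the Harnack property holds.
\end{proposition}
\begin{proof}
Fix $M$, and let $\dist(x,y)\le M\sqrt T$ and $\fm_y^{3T}(U)\ge1/2$. Let $b\ge1$ be a constant to be chosen, and let $f$ equal $1$ on $U$ and $e^{-b}$ elsewhere. For $T\le j\le2T$ define
\[
u_j:=P^{3T-j}f,\qquad\phi_j:=\log u_j,\qquad\Psi_j:=P^j\phi_j.
\]
Jensen's inequality gives $P^{3T}\log f\le\Psi_j\le\log P^{3T}f\le0$.

We have $\Lip\phi_j\le Ae^b/\sqrt T$, which is at most $1$ for large $T$. For $j>T$, the difference $\phi_{j-1}-P\phi_j=\log Pe^{\phi_j}-P\phi_j$ then lies between $c|\nabla\phi_j|^2$ and $|\nabla\phi_j|^2$, where $c>0$ depends only on $\eta$. Lemma \ref{lem:parts} gives $\|Pu_j-u_j\|_\infty\le v_{\lfloor T/2\rfloor}^2$. Hence $\|P\phi_j-\phi_j\|_\infty=O_b(1/T)$.

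Apply Lemma \ref{lem:BE} to $\phi_j\sqrt T/(Ae^b)$, with $\delta=(Ae^b)^{-2}$. When $T$ is large in terms of $b$, we obtain, for $T<j\le2T$,
\begin{equation}\label{eq:HJ}
|\nabla\Psi_j|^2\le C_1P^{j-1}|\nabla\phi_j|^2+\frac1T\le C_2(\Psi_{j-1}-\Psi_j)+\frac1T,
\end{equation}
where $C_2$ does not depend on $b$. Choose $C_3\ge1$, also independent of $b$, such that $(C_3^2-1)/C_2>\frac12+C_3M$, and put $\nu:=C_3\sqrt{b/T}$.

We now move a pair $(z,j)$, starting from $(y,2T)$, until $z=x$ or $j=T$. Initially $\Psi_j(z)\ge-b/2$.
\begin{itemize}
\item If $|\nabla\Psi_j|(z)\le\nu$, move $z$ one step along a geodesic towards $x$. This lowers $\Psi_j(z)$ by at most $\nu$.
\item Otherwise, replace $j$ by $j-1$. By \eqref{eq:HJ}, this raises $\Psi_j(z)$ by at least $(C_3^2b-1)/(C_2T)$.
\end{itemize}
If the procedure reached $j=T$, we would have
\[
\Psi_T(z)\ge-b/2-C_3M\sqrt b+(C_3^2b-1)/C_2>0,
\]
which is impossible. So it reaches $z=x$, and
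\[
\log\big(e^{-b}+\fm_x^{3T}(U)\big)\ge\Psi_j(x)\ge-b/2-C_3M\sqrt b.
\]
Fix $b$ so large that the right side is at least $\log2-b$. Then $\fm_x^{3T}(U)\ge e^{-b}$.
\end{proof}

\section{Vanishing Curvature at Large Scales}\label{sec:flat}

In this section we verify the Harnack property under two other hypotheses, neither of which involves $W_2$. Both proofs use the next lemma. Informally, its assumption says that an exponentially tilted walk from $z$ gains a definite distance on the walk from $y$.

\begin{lemma}\label{lem:barrier}
Let $\tau,N$ be positive integers and let $\lambda,\rho,R>0$. Suppose that
\begin{equation}\label{eq:gain}
\lambda^{-1}\log P^\tau e^{\lambda\psi}(z)\ge P^\tau\psi(y)-\dist(z,y)+R/N
\end{equation}
whenever $\Lip\psi\le1$ and $\rho<\dist(z,y)\le R$. Then, for $0\le f\le1$ and $n\ge0$, the function $u:=P^{n+N\tau}f$ satisfies
\[
u(y)\le\frac{e^{\lambda R}-1}{\lambda R}\,u(x)+\frac{\dist(x,y)}R+\rho v_n\qquad\text{for all }x,y.
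\]
\end{lemma}
\begin{proof}
For $0\le i\le N$ put
\[
u_i:=P^{n+(N-i)\tau}f,\qquad\psi_i(z):=\max_w\big(Ru_i(w)-\dist(z,w)\big).
\]
The maximum is attained in $B(z,R)$. Also $\Lip\psi_i\le1$ and $Ru_i\le\psi_i\le R$.

Call $(i,z)$ \emph{close} if $\psi_i(z)\le R(u_i(z)+\rho v_n)$. Suppose that $i<N$ and $(i,z)$ is not close. A maximizer $w$ then has $\dist(z,w)>\rho$, because $\Lip u_i\le v_n$. Since $P^\tau\psi_{i+1}(w)\ge Ru_i(w)$, assumption \eqref{eq:gain} gives
\[
P^\tau e^{\lambda\psi_{i+1}}(z)\ge e^{\lambda(\psi_i(z)+R/N)}.
\]

Run the walk from $x$. Let $\sigma$ be the first $i<N$ for which $(i,X_{i\tau})$ is close, and let $\sigma:=N$ if there is none. The process $\exp\big(\lambda\psi_i(X_{i\tau})-\lambda iR/N\big)$, stopped at $\sigma$, is a submartingale. Whether or not $\sigma=N$, we have
\[
\psi_\sigma(X_{\sigma\tau})-\sigma R/N\le R\big(u_\sigma(X_{\sigma\tau})+\rho v_n\big).
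\]
Moreover, $\bbE u_\sigma(X_{\sigma\tau})=u(x)$, and $e^{\lambda Rt}\le1+(e^{\lambda R}-1)t$ for $t\in[0,1]$. Therefore
\[
e^{\lambda\psi_0(x)}\le e^{\lambda R\rho v_n}\big(1+(e^{\lambda R}-1)u(x)\big).
\]
Take logarithms and use $\psi_0(x)\ge Ru(y)-\dist(x,y)$.
\end{proof}

\begin{proposition}\label{prop:flatp}
If $\kappa_1=0$ and $K_p<\infty$ for some $p>1$, then the Harnack property holds.
\end{proposition}
\begin{proof}
Proposition \ref{prop:hell} gives $v_n=O(n^{-1/2})$. Let $\tau$ be large, $\lambda:=\tau^{-1/2}$ and $\Lip\psi\le1$. By Corollary \ref{cor:key}(ii) and Lemma \ref{lem:mart}(ii), there is $c_1>0$ such that $|\nabla P^\tau\psi|(w)\ge1/2$ implies $\dev(w)\ge2c_1\sqrt\tau$. Put $\ell:=\lfloor c_1\sqrt\tau/(2K_1)\rfloor$.

Let $\dist(z,y)>2\ell$, and let $z'$ lie at distance $\ell$ from $z$ on a geodesic to $y$. Since $\kappa_1=0$, there are numbers $\varepsilon_\tau\ge0$ tending to zero such that
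\begin{equation}\label{eq:eps}
P^\tau\psi(w)\ge P^\tau\psi(y)-(1+\varepsilon_\tau)\dist(w,y)\qquad\text{for }w\in\{z,z'\}.
\end{equation}
If $P^\tau\psi(z)\ge P^\tau\psi(z')-\ell/2$, use Jensen's inequality and \eqref{eq:eps} at $z'$. Otherwise $|\nabla P^\tau\psi|\ge1/2$ somewhere in $B(z,\ell)$, so $\dev(z)\ge c_1\sqrt\tau$ by Lemma \ref{lem:mart}(iv). In that case use Lemma \ref{lem:mart}(iii) and \eqref{eq:eps} at $z$. Both cases give, for a constant $c_2>0$,
\[
\lambda^{-1}\log P^\tau e^{\lambda\psi}(z)\ge P^\tau\psi(y)-(1+\varepsilon_\tau)\dist(z,y)+2c_2\sqrt\tau.
\]

Given $M$, take
\[
R:=8M\sqrt T,\qquad\tau:=\lfloor\delta^2T\rfloor,\qquad N:=\lceil R/(c_2\sqrt\tau)\rceil,\qquad\rho:=2\ell.
\]
Here $\delta>0$ is fixed and so small that $N\tau\le T$ and $\rho v_{2T}\le1/8$. For large $T$ we have $\varepsilon_\tau R\le c_2\sqrt\tau$, so \eqref{eq:gain} holds, and $\lambda R$ stays bounded. Apply Lemma \ref{lem:barrier} with $f=\mathbf 1_U$ and $n=3T-N\tau$. For $\dist(x,y)\le M\sqrt T$ it gives $\fm_y^{3T}(U)\le C\,\fm_x^{3T}(U)+1/4$.
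\end{proof}

\begin{proposition}\label{prop:flat1}
Suppose that $W_1(\fm_x^n,\fm_y^n)\le\dist(x,y)+Q$ for a constant $Q$ and all $n,x,y$. Then the Harnack property holds.
\end{proposition}
\begin{proof}
Note that $K_1\le1+Q$.

\smallskip
\textbf{Step 1.} We find $\Lambda$ such that, for all large $\tau$ and $\lambda:=\Lambda/\tau$,
\begin{equation}\label{eq:one}
\lambda^{-1}\log P^\tau e^{\lambda\psi}(z)\ge P^\tau\psi(y)-\dist(z,y)+1
\end{equation}
whenever $\Lip\psi\le1$ and $\dist(z,y)>\Lambda\sqrt\tau$. By Jensen's inequality we may assume that $P^\tau\psi(y)-P^\tau\psi(z)>\dist(z,y)-1$.

The functions $g_j:=P^{\tau-j}\psi$ satisfy $g_j(w')-g_j(w)\le\dist(w,w')+Q$. Put $\ell:=\lceil8Q\rceil+5$ and $L:=4\ell$, and fix $j\in[L,\tau]$. Run the walk from $z$, and couple a variable $Y$ of law $\fm_y^j$ optimally with $X_j$. The variable
\[
\xi:=\dist(X_j,Y)+Q-g_j(Y)+g_j(X_j)
\]
is nonnegative, with mean at most $2Q+1$. Each of the following events has probability at least $3/4$:
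\begin{itemize}
\item $\xi\le8Q+4$, by Markov's inequality;
\item $g_j(Y)-g_j(X_j)\ge\ell+Q$, by Lemma \ref{lem:mart}(i) and Chebyshev's inequality, provided that $\Lambda\ge8K_1+\ell+Q+1$;
\item $\dist(X_{j-L},X_j)\le3\ell$, by \eqref{eq:lazy}.
\end{itemize}
On their intersection $\dist(X_j,Y)\ge\ell$. Let $X'$ lie at distance $\ell$ from $X_j$ on a geodesic to $Y$. Then $X'\in B(X_{j-L},L)$, and
\[
g_j(X')\ge g_j(Y)-\dist(X',Y)-Q=g_j(X_j)+\ell-\xi\ge g_j(X_j)+1.
\]
By \eqref{eq:osc}, the martingale $Z_j=g_j(X_j)$ satisfies $\bbE|Z_j-Z_{j-L}|\ge\eta^L/4$.

Summing squares over the multiples of $L$ gives $\Var Z_\tau\ge c\tau$. Hence $\dev(z)\ge c'\sqrt\tau$, with $c'$ independent of $\Lambda$. For large $\tau$, Lemma \ref{lem:mart}(iii) bounds the left side of \eqref{eq:one} from below by
\[
P^\tau\psi(z)+c'^2\Lambda/16\ge P^\tau\psi(y)-\dist(z,y)-Q+c'^2\Lambda/16.
\]
A large $\Lambda$ gives \eqref{eq:one}. Thus Lemma \ref{lem:barrier} applies with $\rho=\Lambda\sqrt\tau$ and any positive integer $N=R$.

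\smallskip
\textbf{Step 2.} We prove that $v_n=O(n^{-1/2})$. Suppose $v_n\le a$. Take $R:=\lceil4K_1/a\rceil$ and $\tau:=\lceil8\Lambda R\rceil$. Then $\lambda R\le1/8$. If $a$ is small, then $\tau$ is large and $\rho v_n\le1/8$. So, for $0\le f\le1$, the function $u:=P^{n+R\tau}f$ satisfies
\[
u(y)-u(x)\le\tfrac14+\dist(x,y)/R.
\]
The function $\tilde u(y):=\inf_x\big(u(x)+\dist(x,y)/R\big)$ has $\Lip\tilde u\le1/R$ and $0\le u-\tilde u\le1/4$. Therefore $\Lip(P^nu)\le K_1/R+v_n/4\le a/2$. We have shown that, for all $a$ up to some $a_0>0$,
\[
v_n\le a\quad\Longrightarrow\quad v_{2n+\lceil C/a^2\rceil}\le a/2.
\]
By Corollary \ref{cor:key}(i), $v_{n_0}\le a_0$ for some $n_0$. Iterating gives $v_{n_k}\le2^{-k}a_0$ with $n_{k+1}\le2n_k+C4^k$. Thus $n_k=O(4^k)$, as required.

\smallskip
\textbf{Step 3.} Given $M$, take $R:=\lceil8M\sqrt T\rceil$, $\tau:=\lfloor T/R\rfloor$ and $n:=3T-R\tau$. As $T\to\infty$, the product $\lambda R$ stays bounded and $\rho v_n\to0$. For large $T$ and $\dist(x,y)\le M\sqrt T$, Lemma \ref{lem:barrier} gives $\fm_y^{3T}(U)\le C\,\fm_x^{3T}(U)+1/4$.
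\end{proof}

\section{Flows and Couplings on Groups of Polynomial Growth}\label{sec:flow}

We turn to the converse direction. Let $\Gamma$ be virtually nilpotent, so that $|B(e,r)|\asymp r^d$ for some $d$. We use the estimates of Hebisch and Saloff-Coste \cite[Theorem 5.1]{HSC}: there is $C_0$ such that, for $m\ge1$,
\begin{align}
\mu^m(z)+\sqrt m\,|\nabla\mu^m|(z)&\le C_0\,m^{-d/2}e^{-|z|^2/(C_0m)}&&\text{for all }z,\label{eq:up}\\
\mu^m(z)&\ge C_0^{-1}m^{-d/2}e^{-C_0|z|^2/m}&&\text{for }|z|\le m/C_0.\label{eq:low}
\end{align}
The two exponents differ, so we will apply these bounds only to a small fraction $m$ of the time $n$.

A \emph{flow} will mean a finitely supported function $F\ge0$ on oriented edges. Put
\[
|F|(z):=\sum_{z'\sim z}F(z,z'),\qquad\dvg F(z):=\sum_{z'\sim z}\big(F(z,z')-F(z',z)\big).
\]

\begin{lemma}\label{lem:BeBr}
Let $p>1$, and let $\nu_0,\nu_1$ be finitely supported probability measures. Suppose that $\dvg F=\nu_0-\nu_1$ and $\sum_z|F|(z)^p/\nu_i(z)^{p-1}\le b^p$ for $i=0,1$, where $0/0:=0$. Then $W_p(\nu_0,\nu_1)\le\max(1,p2^{p-1}b)$.
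\end{lemma}
\begin{proof}
Put $\nu_t:=(1-t)\nu_0+t\nu_1$. Start a Markov jump process from $\nu_0$, with rates $F(z,z')/\nu_t(z)$ at time $t\in[0,1]$. The rates are bounded, and the forward equation shows that the law at time $t$ is $\nu_t$. By convexity, the total jump rate $r_t$ at the current position satisfies $\|r_t\|_p\le b$. If $N_t$ is the number of jumps up to time $t$, then
\[
\bbE N_1^p=\int_0^1\bbE\big[\big((N_t+1)^p-N_t^p\big)r_t\big]\,dt\le pb\,(1+\|N_1\|_p)^{p-1}.
\]
The claim follows, since the process travels a distance at most $N_1$.
\end{proof}

\begin{lemma}\label{lem:flow}
There is a positive integer $M$ such that, for all positive integers $k,n$, $m:=\lceil n/k\rceil$ and $s\in S$, some flow $F$ satisfies
\[
\dvg F=\fm_e^n-\fm_s^n,\qquad|F|\le C_k\min\big(\fm_e^{n+Mm},\fm_s^{n+Mm}\big).
\]
Here $C_k$ does not depend on $n$.
\end{lemma}
\begin{proof}
Call a function $\gamma\ge0$ \emph{Gaussian} if it is supported in $B(e,Cm)$ and $\gamma(z)\le Cm^{-d/2}e^{-|z|^2/(Cm)}$, where $C$ is a large constant depending only on $\Gamma,S$. By \eqref{eq:low}, there is a positive integer $M_1$ such that every Gaussian function satisfies
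\begin{equation}\label{eq:dom}
\gamma\le C(t/m)^{d/2}\,\fm_o^t\qquad\text{for all }t\ge M_1m\text{ and }o\in\{e,s\}.
\end{equation}
Put $M:=2M_1$ and $\sigma:=\fm_e^m-\fm_s^m$. By \eqref{eq:up} and inversion, $\sqrt m\,|\sigma|$ is Gaussian. We need a flow with divergence $\sigma*\mu^{n-m}$.

For each $g\in\Gamma$ fix a geodesic $e=g_0,g_1,\dots,g_{|g|}=g$. We send mass from $x$ to $xg$ along the path $(xg_i)_i$, and we send negative mass by reversing the path.

First send the mass $\sigma(x)\mu^m(xg)$ from $x$ to $xg$, for all $x,g$. Since $\sigma$ has total mass zero, the resulting flow $F'$ has divergence $\sigma$. If $z=xg_i$, then both $|g|$ and $|z|$ are at most $2(|x|+|xg|)$. Thus \eqref{eq:up} gives
\[
|F'|(z)\le Cm^{-d-1/2}e^{-|z|^2/(Cm)}\sum_g(|g|+1)e^{-|g|^2/(Cm)}.
\]
The sum is $O(m^{(d+1)/2})$. So $|F'|$ is Gaussian, and \eqref{eq:dom} bounds it as required.

Next divide $[0,n-m]$ into at most $k$ intervals $[t,t+m']$ with integer endpoints and $m'\le m$. For each interval, send the mass $-(\sigma*\mu^t)(x)\mu^{m'}(g)$ from $x$ to $xg$, for all $x,g$. This flow $F_t$ satisfies
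\[
\dvg F_t=\sigma*\mu^{t+m'}-\sigma*\mu^t,\qquad|F_t|\le|\sigma|*\mu^t*\Phi,
\]
where $\Phi:=\sum_g\mu^{m'}(g)\sum_i\mathbf 1_{g_i}$. By \eqref{eq:up}, $\sum_h\Phi(h)e^{|h|^2/(2C_0m)}\le C\sqrt m$. Since $|zh^{-1}|^2\ge|z|^2/2-|h|^2$, it follows that $m^{-1/2}\mu^m*\Phi$ is Gaussian. Apply \eqref{eq:dom} to $\sqrt m\,|\sigma|$ at time $n+(M_1+1)m-t$, and then to $m^{-1/2}\mu^m*\Phi$ at time $M_1m$. For $o\in\{e,s\}$ we obtain
\[
|F_t|\le C_k\,\fm_o^{n+M_1m}*\big(m^{-1/2}\mu^m*\Phi\big)\le C_k\,\fm_o^{n+Mm}.
\]
The flow $F:=F'+\sum_tF_t$ has the required properties.
\end{proof}

The next lemma removes the extra time $Mm$. The idea is to shorten the part of the walk which travels least.

\begin{lemma}\label{lem:time}
For every $p>1$ and every positive integer $M$, there are $k,c,C$ such that, for all large $n$ and $m:=\lceil n/k\rceil$, we can write $\mu^{n+Mm}=\varrho\,\mu^n+\omega$ with $\varrho,\omega\ge0$ and
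\[
\sum_z\varrho(z)^p\mu^n(z)\le C,\qquad\omega(\Gamma)\le Ce^{-cn}.
\]
\end{lemma}
\begin{proof}
Take $k=(M+1)\ell$, with $\ell$ to be chosen. For large $n$, a walk of $n+Mm$ steps from $e$ contains $\ell$ disjoint blocks of $(M+1)m$ steps. Let $g_1,\dots,g_\ell$ be their increments, and put $\Theta:=\min_i|g_i|^2/m$. By \eqref{eq:up} and \eqref{eq:low}, there is $C'$, independent of $\ell$, such that $\bbP(\Theta\ge t)\le(C'e^{-t/C'})^\ell$ for all $t\ge0$, and
\[
\mu^{(M+1)m}(g)\le C'e^{C't}\mu^m(g)\qquad\text{if }|g|^2/m\le t+1\le m/C_0^2.
\]

For an integer $t\ge0$ with $t+1\le m/C_0^2$, let $\nu_t(z):=\bbP(X_{n+Mm}=z,\ t\le\Theta<t+1)$. On this event, some block has $|g_i|^2/m<t+1$. Replacing that block by one of $m$ steps, and summing over $i$, gives $\nu_t\le\ell C'e^{C't}\mu^n$. The density $\varrho_t:=\nu_t/\mu^n$ therefore satisfies
\[
\sum_z\varrho_t(z)^p\mu^n(z)\le\big(\ell C'e^{C't}\big)^{p-1}\big(C'e^{-t/C'}\big)^\ell.
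\]
Choose $\ell>pC'^2$, so that the right side decays exponentially in $t$. Then $\varrho:=\sum_t\varrho_t$ is bounded in $L^p(\mu^n)$. The remaining mass is at most $\bbP(\Theta\ge m/C_0^2-1)\le Ce^{-cn}$.
\end{proof}

\begin{proposition}\label{prop:conv}
If $\Gamma$ is virtually nilpotent, then $K_p<\infty$ for all $p<\infty$.
\end{proposition}
\begin{proof}
It suffices to bound $W_p(\fm_e^n,\fm_s^n)$ for $p>1$, $s\in S$ and large $n$. Take $M$ from Lemma \ref{lem:flow}, then $k$ from Lemma \ref{lem:time}, and then the flow $F$. Use Lemma \ref{lem:time} and its translate by $s$, and let $\omega$ be the sum of the two remainders. We obtain $|F|\le C(\varrho_o\fm_o^n+\omega)$ for $o\in\{e,s\}$, with $\varrho_o$ bounded in $L^p(\fm_o^n)$. Hence
\[
\sum_z|F|(z)^p/(\fm_o^n+\omega)(z)^{p-1}\le C.
\]
By Lemma \ref{lem:BeBr}, the measures $\nu_o:=(\fm_o^n+\omega)/(1+\omega(\Gamma))$ satisfy $W_p(\nu_e,\nu_s)\le C$. All supports lie in $B(e,Cn)$, so $W_p(\nu_o,\fm_o^n)\le Cn\,\omega(\Gamma)^{1/p}\to0$.
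\end{proof}

\section{The Two Characterizations}\label{sec:main}

We can now combine the preceding sections. In both theorems, $\Gamma$ is an infinite finitely generated group, and $\cG$ is its Cayley graph for any finite symmetric generating set.

\begin{theorem}\label{thm:nilp}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Gamma$ is virtually nilpotent.
\item[(b)] $\sup_nW_2(\fm_x^n,\fm_y^n)<\infty$ for all adjacent $x,y$.
\item[(c)] $K_p<\infty$, or equivalently $\kappa_p>-\infty$, for every $p\in[1,\infty)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition \ref{prop:conv} shows that (a) implies (c), which implies (b). There are finitely many edges up to translation, so (b) says that $K_2<\infty$. Propositions \ref{prop:quad} and \ref{prop:har} then give (a).
\end{proof}

For the second theorem we use the following result of Brena and Bru\`e \cite[Section 1.2]{BB}. If $\Gamma$ is virtually nilpotent and not virtually abelian, then there are $g_n\in\Gamma$ with $\lim|g_n|/n\in(0,\infty)$ and $\limsup\kappa_{n^2,1}(e,g_n)<0$. In particular, $\kappa_1<0$.

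\begin{theorem}\label{thm:ab}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Gamma$ is virtually abelian.
\item[(b)] There is $Q$ such that $W_1(\fm_x^n,\fm_y^n)\le\dist(x,y)+Q$ for all $n,x,y$.
\item[(c)] $\kappa_p=0$ for some $p\in(1,\infty)$.
\item[(d)] $\kappa_p=0$ for every $p\in[1,\infty)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a). Let $\Gamma_0$ be an abelian normal subgroup of finite index, with coset representatives of length at most $R$. For $a\in\Gamma_0$ and the walk from $e$, we have $X_n^{-1}aX_n=t^{-1}at$, where $t$ represents the coset of $X_n$. The coupling $(X_n,aX_n)$ thus gives $W_p(\fm_e^n,\fm_a^n)\le|a|+2R$. Every $y$ is within distance $R$ of $\Gamma_0$, so
\[
W_p(\fm_e^n,\fm_y^n)\le|y|+(3+K_p)R.
\]
With Proposition \ref{prop:conv}, this proves (b) and (d). (The implication from (a) to (b) is also in \cite{BB}.) Clearly (d) implies (c).

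Each of (b) and (c) implies $\kappa_1=0$. Each also implies the Harnack property: use Proposition \ref{prop:flat1} for (b), and Lemma \ref{lem:kappa} with Proposition \ref{prop:flatp} for (c). So $\Gamma$ is virtually nilpotent by Proposition \ref{prop:har}, and then virtually abelian by the result of Brena and Bru\`e.
\end{proof}

\section{A Curvature Gap for Linear and Solvable Groups}\label{sec:solv}

For the groups in this section, an explicit Kantorovich potential settles the case $p=1$ with no assumption on the rate of convergence.

\begin{theorem}\label{thm:solv}
Let $\Gamma$ be an infinite finitely generated group which is linear or virtually solvable. If $\Gamma$ is not virtually nilpotent, then $\kappa_1\le-1$. Consequently, $\kappa_1=0$ if and only if $\Gamma$ is virtually abelian.
\end{theorem}
\begin{proof}
The second statement follows from the first and Section \ref{sec:main}. For the first we may assume $K_1<\infty$. Then $v_n\to0$ by Corollary \ref{cor:key}, so $\Gamma$ is amenable. By the Tits alternative \cite{Tits}, it is virtually solvable in either case.

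\smallskip
\textbf{An affine action.} By a theorem of Groves \cite{Grv} (see \cite{Bre}), a subgroup $\Gamma_0$ of finite index acts on a field by maps $t\mapsto a(g)t+b(g)$, with an image which is not virtually nilpotent. Some $a(g)$ thus has infinite order, and the image contains infinitely many translations. We may take the field to be finitely generated. By \cite[Lemma 4.1]{Tits}, it has an absolute value $\|\cdot\|$ with $\|a(g)\|\ne1$.

Fix representatives $q$ of the cosets $\Gamma_0q$, including $e$, and extend $a,b$ to $\Gamma$ by $a(gq):=a(g)$ and $b(gq):=b(g)$. Put $h:=-\alpha^{-1}\log\|a\|$. The function $r\mapsto\max\{h(z')-h(z):\dist(z,z')\le r\}$ is subadditive and grows linearly. Choose $\alpha>0$ so that it equals $r+o(r)$. Then, for each $\varepsilon\in(0,1)$ and $s\in S$,
\[
|h(z)-h(z')|\le(1+\varepsilon)\dist(z,z')+C_\varepsilon,\qquad\|b(zs)-b(z)\|\le Ce^{-\alpha h(z)}.
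\]

The increments of $h(X_j)$ are given by an antisymmetric function on the edges of the finite Schreier graph $\Gamma_0\backslash\cG$. Thus $h(X_j)$ is a martingale with bounded increments plus a bounded term, and the invariance principle for finite Markov chains applies. The limiting variance $\sigma^2$ is positive, since otherwise $h$ would be bounded.

\smallskip
\textbf{The potentials.} Fix $\varepsilon$ and large integers $M,k$, and let $r\to\infty$. Choose $g\in\Gamma$ with $|g|\le r+O(1)$ and $h(g)=r+o(r)$. Let $t_1,\dots,t_k\in\Gamma_0$ be fixed elements acting as distinct translations, and put $y_i:=t_ig$. Then $h(y_i)=h(g)$ and $b(y_i)=b(g)+b(t_i)$. Take functions $\chi_i$ from the field to $[0,1]$, with disjoint supports and Lipschitz constants independent of $r$, such that $\chi_i=1$ on a ball of fixed radius around $b(y_i)$. Define
\[
\psi:=h-\varepsilon r,\qquad f_i:=2(\chi_i\circ b)\,\psi_+-|\psi|,\qquad n:=\lfloor(Mr/\sigma)^2\rfloor.
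\]

We claim that, for large $r$ and all $z,z'\in B(e,2n)$,
\begin{equation}\label{eq:pot}
|f_i(z)-f_i(z')|\le(1+\varepsilon)\dist(z,z')+2C_\varepsilon+1.
\end{equation}
Along a path of length at most $4n$ inside $\{\psi>0\}$, the value of $b$ changes by $O(ne^{-\alpha\varepsilon r})$. This proves \eqref{eq:pot} if a geodesic from $z$ to $z'$ stays in $\{\psi>0\}$. It is also clear if $\psi(z),\psi(z')\le0$, because $f_i=\psi$ there. In the remaining case, a geodesic contains a vertex $w$ with $\psi(w)\le0$, and
\[
|f_i(z)-f_i(z')|\le|\psi(z)|+|\psi(z')|\le|\psi(z)-\psi(w)|+|\psi(w)-\psi(z')|.
\]
This proves the claim.

\smallskip
\textbf{The estimate.} Let $(Z_t)$ be a standard Brownian motion. If $\psi$ stays positive along the walk from $y_i$, then $\chi_i(b(X_n))=1$. The invariance principle, and optional stopping for $1-\varepsilon+MZ_t$ at its first zero, give
\[
r^{-1}P^nf_i(y_i)\ge2(1-\varepsilon)-\bbE|1-\varepsilon+MZ_1|-o(1).
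\]
Since $\sum_i\chi_i\le1$, some $i$ satisfies
\[
r^{-1}P^nf_i(e)\le M/k-\bbE|MZ_1|+o(1).
\]
Finally, $\bbE|1-\varepsilon+MZ_1|-\bbE|MZ_1|\le1/M$. For this $i$, inequality \eqref{eq:pot} yields
\[
(1+\varepsilon)\,W_1(\fm_e^n,\fm_{y_i}^n)\ge\Big(2-2\varepsilon-\frac1M-\frac Mk-o(1)\Big)r,
\]
while $|y_i|=r+o(r)$. Letting $k\to\infty$, then $M\to\infty$ and $\varepsilon\to0$, we obtain $\kappa_1\le-1$.
\end{proof}

\section{The Remaining Exponents}\label{sec:open}

Boundedness of $W_1$, the question behind \cite{Gou}, is compatible with exponential growth. Suppose that a walk has $v_n=O(n^{-1/2})$ and $\bbE_e|X_n|^2=O(n)$. For $s\in S$ put
\[
b_n:=\Big(\sum_z|z|^2\,|\fm_e^n(z)-\fm_s^n(z)|\Big)^{1/2}.
\]
Minkowski's inequality gives $b_{n+m}\le b_n+(2v_n\bbE_e|X_m|^2)^{1/2}$, so $b_n=O(n^{1/4})$. Routing the mass through $e$ then gives $W_1(\fm_e^n,\fm_s^n)\le(2v_n)^{1/2}b_n=O(1)$. This applies to the walk on the lamplighter group $(\mathbb Z/2\mathbb Z)\wr\mathbb Z$ for which $v_n\asymp n^{-1/2}$ is shown in \cite{Gou}. The exponents between $1$ and $2$ are left open.

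\begin{problem}
If $K_p<\infty$ for some $p\in(1,2)$, must $\Gamma$ be virtually nilpotent?
\end{problem}

By Section \ref{sec:growth} and Lemma \ref{lem:parts}, a counterexample would be a group of intermediate growth with a diffusive random walk. The existence of such a group is itself an open problem \cite{EZ}.

\begin{problem}
If $\kappa_1=0$, must $\Gamma$ be virtually abelian?
\end{problem}

By our results, a counterexample would be amenable, and neither linear nor virtually solvable. It would have $K_p=\infty$ for every $p>1$, and $W_1(\fm_x^n,\fm_y^n)-\dist(x,y)$ would be unbounded above.

\end{document}
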